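\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\diver}{\mathop{\rm div}\nolimits}
\newcommand{\rot}{\mathop{\rm rot}\nolimits}
\newcommand{\tr}{\mathop{\rm tr}\nolimits}
\newcommand{\SVect}{\text{\upshape SVect}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\p}{\partial}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cT}{{\mathcal T}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Instability of integrable steady Euler flows]{Nonlinear instability of integrable steady flows\\ of the 3D Euler equation}
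\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a steady solution of the 3D Euler equation whose vortex lines twist along a family of invariant tori is Lyapunov unstable, unless on these tori the velocity is a constant multiple of the vorticity plus a uniform drift. The instability is generic, and it is triggered by perturbations that are arbitrarily small in $C^\infty$. More precisely, the steady flow has a neighbourhood which is abandoned in finite time by the solutions issued from an open and dense set of smooth initial conditions. This neighbourhood is measured with one derivative of the vorticity, or with two in a degenerate case. The result holds on any compact Riemannian 3-manifold and requires neither a symmetry nor any information on the linearized equation. The proof combines the creation of a nondegenerate closed vortex line out of a resonant torus with explicit Lyapunov functions built from the return map of this line.
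\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

In two dimensions an ideal fluid has many stable equilibria, thanks to Arnold's energy method~\cite{Ar66}. In three dimensions the hypothesis of this method is never fulfilled~\cite{Ro91,SV93}, and it is a long-standing problem to show that steady flows are unstable. Yudovich conjectured that every steady flow has arbitrarily small perturbations which gradually lose their smoothness, see~\cite{Yu00,MSY08} and~\cite[Conjecture~1.5]{AS26}. The instability problem is particularly awkward for integrable flows, whose streamlines lie on invariant tori. Their particles separate only linearly in time, and the linearized equation need not have exponentially growing solutions. In this paper we solve the instability problem for integrable flows with twisting vortex lines, apart from an explicit exceptional class.

Let $M$ be a compact oriented Riemannian 3-manifold, possibly with boundary, and let $\mu$ be its volume form. We write $\SVect(M)$ for the space of $C^\infty$ divergence-free vector fields tangent to $\p M$. For $v_0\in\SVect(M)$ the Euler equation
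\begin{equation}\label{E:euler}
\p_tv+\nabla_vv=-\nabla p\,,\qquad \diver v=0\,,
\end{equation}
has a unique smooth solution $v(t)=\cS_t(v_0)$ on a maximal interval $0\le t<t^*(v_0)$, see~\cite{EM70}. Its vorticity $\om=\rot v$ is frozen in the fluid. That is, if $\Phi_t$ is the flow of the fluid particles, then
\begin{equation}\label{E:frozen}
\om(t)=(\Phi_t)_*\,\om(0)\,.
\end{equation}
We measure the distance between velocity fields with the norms
$$
\|v\|_j:=\|v\|_{L^2(M)}+\|\rot v\|_{C^j(M)}\,,\qquad j=1,2\,,
$$
and denote by $B_\delta(u;j)\subset\SVect(M)$ the corresponding open balls. By Schauder's estimates $\|v\|_{C^j(M)}\le C\|v\|_j$. Since a smooth solution can be continued while its $C^1$ norm stays bounded (cf.~\cite{BKM,Fe93}), $\|\cS_t(v_0)\|_1$ is unbounded whenever $t^*(v_0)<\infty$.

To state the results, let $u_0\in\SVect(M)$ be a steady solution with vorticity $\om_0$. A \emph{shell} of $u_0$ is a domain in the interior of $M$ with coordinates $(\theta_1,\theta_2,\rho)\in\T^2\times I$, where $\T^2=\R^2/\Z^2$ and $I$ is an open interval, such that $\mu=d\theta_1\wedge d\theta_2\wedge d\rho$ and
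\begin{equation}\label{E:shell}
u_0=a_1(\rho)\p_{\theta_1}+a_2(\rho)\p_{\theta_2}\,,\qquad
\om_0=b_1(\rho)\p_{\theta_1}+b_2(\rho)\p_{\theta_2}\ne0\,.
\end{equation}
By Arnold's structure theorem~\cite[Chapter~II.1]{AKh}, each component of a regular level set of the Bernoulli function that does not meet $\p M$ lies in a shell. (The volume density in Arnold's coordinates is invariant under $u_0$ and $\om_0$, so it depends on $\rho$ only and can be absorbed in this coordinate.) In particular, on a closed manifold every steady flow with a nonconstant Bernoulli function has shells.

We regard $a=(a_1,a_2)$ and $b=(b_1,b_2)$ as plane curves and write $a\wedge b=a_1b_2-a_2b_1$. A shell is called
\begin{itemize}
\item \emph{twisted} if $b\wedge b'\neq0$ on $I$, so that the slope of the vortex lines changes from torus to torus;
\item \emph{affine} if $a=\lambda b+c$ on $I$ for some constants $\lambda\in\R$ and $c\in\R^2$.
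\end{itemize}
The first property is the usual nondegeneracy condition of KAM theory. The second one says that, up to a uniform drift along the tori, $u_0$ is a constant multiple of its vorticity.

\begin{theorem}\label{T:main}
Let $u_0$ be a steady Euler flow with a twisted shell that is not affine. Put $j=1$ if $a'\wedge b'$ does not vanish identically on this shell, and $j=2$ otherwise. Then there are $\delta>0$ and a set $\cO\subset B_\delta(u_0;j)$, open for the norm $\|\cdot\|_j$ and dense in this ball for the $C^\infty$ topology, such that every $v_0\in\cO$ satisfies
$$
\|\cS_t(v_0)-u_0\|_j>\delta\qquad\text{for some } t\in(0,t^*(v_0))\,.
$$
In particular, there are initial conditions converging to $u_0$ in $C^\infty$ whose solutions all leave $B_\delta(u_0;j)$.
\end{theorem}

The second theorem bounds the escape time. It also covers flows without twist, such as vortex rings without swirl.

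\begin{theorem}\label{T:time}
Suppose that the vortex lines of $u_0$ are closed on a torus $\{\rho=\rho_0\}$ of a shell, and that $a'\wedge b'\ne0$ at $\rho_0$. Then there is $\delta>0$ with the following properties.
\begin{enumerate}
\item Let $b\wedge b'\ne0$ at $\rho_0$. Take any $w\in\SVect(M)$ whose circulation along the vortex lines of this torus, as a function on the circle of these lines, has a nondegenerate critical point. Then for all small $\eps\ne0$ one has
\begin{equation}\label{E:exit}
\|\cS_t(u_0+\eps w)-u_0\|_1>\delta
\end{equation}
at some time $0<t\le C(w)/|\eps|$.
\item Let $b\wedge b'=0$ at $\rho_0$. Then there is $w\in\SVect(M)$ such that, for all small $\eps\neq0$, \eqref{E:exit} holds at some time $0<t\le C(w)/\eps^2$.
\end{enumerate}
\end{theorem}

So a steady flow that is stable, even in the weak sense that $C^\infty$-small perturbations stay small in the norm $\|\cdot\|_2$, must be very special. All its twisted shells are affine, and $a'\wedge b'$ vanishes on each torus of closed vortex lines in any of its shells. Examples on $\T^3$, on $\mathbb S^3$ and in Euclidean domains are worked out in Appendix~\ref{App}.

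Earlier proofs of nonlinear instability in 3D rely on one of two mechanisms. The first is exponential growth for the linearized equation. It is detected by unstable eigenvalues or by the short-wave method~\cite{FV91,LH91}, and it is transferred to the nonlinear equation under suitable spectral hypotheses~\cite{FSV97,LZ13}. For recent work on integrable flows along these lines see~\cite{AO23} on vortex columns and~\cite{Dai26} on Gavrilov's flows. Exponential growth can be absent, however~\cite{GS19}. The second mechanism is a symmetry that decouples the equation: the third velocity component of a planar flow is a passive scalar, which is how Yudovich showed that almost all planar flows are unstable in 3D~\cite{Yu00}. For a general integrable flow, which need not have any continuous symmetry~\cite{GLT26}, Arnold observed linear growth in a truncation of the linearized equation~\cite{Ar72}. Growth at this rate has to be followed for a time of order $1/\eps$, far beyond the range in which one can justify the linearization.

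There are also growth theorems for planar flows~\cite{Ko02,DEJ24,AS26} in which the perturbation is small in a norm of finite regularity, the same one in which the growth is measured. The recent smooth blow-up solutions~\cite{OAI26,ABC26} start from specially designed data. To our knowledge, Theorems~\ref{T:main} and~\ref{T:time} are the first instability results for smooth perturbations of 3D integrable flows that use neither exponential growth nor symmetry. The statement for an open and dense set of data seems to be new even for shear flows on $\T^3$.

Our starting point is an idea of Khesin, Kuksin and Peralta-Salas~\cite{KKP20}, which builds on~\cite{KKP14}. They observed that a generic perturbation of a nondegenerate shear flow on $\mathbb S^3$ or $\T^3$ breaks a resonant torus of the vorticity and creates a nondegenerate closed vortex line, which the evolution can never remove. Using the KAM tori around this line, they proved that the solution does not \emph{approach} the steady flow. Whether it can \emph{stay near} the steady flow is a different question, on which a conserved quantity by itself gives no information.

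Our proof has two steps. The first one, the creation of the closed vortex line, follows~\cite{KKP20}. In the second one we watch the return map of this line from a fluid particle. By~\eqref{E:frozen} this map changes by conjugation, so its multipliers are conserved (see~\cite{Kh24} for a related use of multipliers as first integrals). As long as the solution is close to $u_0$, the return map is close to the shear of the vortex lines, while the conjugation is driven by a field close to the shear of the streamlines. If the shell is not affine, these two shears do not match. We turn the mismatch into a bounded function of the $1$-jet or the $2$-jet of the return map, whose time derivative is bounded away from zero. The idea of attaching a Lyapunov function to a single particle goes back to Yudovich~\cite{Yu00}, who used particles on rectilinear streamlines.

Let us state what is not proved here. The theorems say nothing about flows all of whose shells are affine, in particular about Beltrami fields with a constant factor, and Remark~\ref{R:sharp} shows that the transport of vorticity alone cannot decide this case. Nor do they cover shells on which the vortex lines have a constant irrational slope. Finally, we prove Lyapunov instability, and not the unbounded growth predicted by Yudovich.

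{\it Notation.} In a shell, the components of a vector along $\p_{\theta_1},\p_{\theta_2},\p_\rho$ carry the subscripts $1,2,\rho$, and derivatives and determinants are computed in these coordinates. Vectors of $\R^2$, such as $a'$ and $b'$, are identified with vectors tangent to the tori. We put $n:=\p_\rho$ and $e:=\p_{\theta_1}$. The positive constants $c$ and $C$ depend only on $u_0$ and on the chosen torus.

\section{Resonant tori, closed vortex lines and the residue}\label{S:lines}

\subsection{Coordinates near a resonant torus}
Throughout the paper we fix a torus of a shell on which the vortex lines are closed and $b'\ne0$. After a shift of $\rho$ and a change of the angles by a matrix in $SL(2,\Z)$, this torus is $\{\rho=0\}$ and
$$
b(0)=(0,1/\tau_0)\,,\qquad \tau_0>0\,.
$$
Its vortex lines are the $\theta_2$-circles, and they have period $\tau_0$. We work in the compact set $D:=\T^2\times[-h,h]$, where $h$ is so small that $b_2(\rho)>0$ and
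\begin{equation}\label{E:inj}
|b(\rho)-b(0)|\ge c|\rho|\qquad\text{for } |\rho|\le h\,.
\end{equation}
The return map of $\om_0$ to any section $\{\theta_2=\text{const}\}$ is
\begin{equation}\label{E:f*}
f_*(\theta_1,\rho)=(\theta_1+\iota(\rho),\rho)\,,\qquad \iota:=b_1/b_2\,,\quad \iota(0)=0\,.
\end{equation}
We say that the torus is \emph{twisted} if $b\wedge b'\ne0$ at $\rho=0$. This is equivalent to $\iota'(0)\ne0$, and in this case we also take $h$ so small that $\iota'\ne0$ on $[-h,h]$.

\subsection{Resonant lines and their transport}

\begin{definition}\label{D:line}
An \emph{$\eta$-resonant line} of a divergence-free field $\om$ is a closed integral curve $\gamma$ that lies in the interior of $D$, is homotopic in $D$ to the vortex lines of $\om_0$ on $\{\rho=0\}$, and has a period $\tau$ with $|\tau-\tau_0|<\eta$. For $x\in\gamma$ let $P$ be the derivative at $x$ of the time-$\tau$ map of $\om$. It fixes $\om(x)$ and induces a map $Q$ of determinant one on $\R^3/\R\om(x)$, which is the linearized return map. The \emph{residue} of $\gamma$ is
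$$
r:=\det(Q-I)=2-\tr Q\,.
$$
\end{definition}

The residue does not depend on $x$, and up to a factor $4$ it is the quantity introduced by Greene~\cite{Gr79}. The line is nondegenerate if $r\ne0$ and elliptic if $0<r<4$.

We shall consider smooth solutions $v(t)$ of~\eqref{E:euler}, with vorticity $\om(t)$, such that
\begin{equation}\label{E:close}
\|v(t)-u_0\|_{C^j(D)}+\|\om(t)-\om_0\|_{C^j(D)}\le\eta\qquad\text{for } 0\le t\le T\,.
\end{equation}
In this section and the next one, $o(1)$ stands for a quantity that tends to zero with $\eta$, uniformly with respect to the solution, the resonant line, $T$ and $t\in[0,T]$.

Let $\gamma_0$ be an $\eta$-resonant line of $\om(0)$. Put $\gamma_t:=\Phi_t(\gamma_0)$, and let $x(t)=\Phi_t(x(0))$ be a particle on it.

\begin{lemma}\label{L:transport}
Assume~\eqref{E:close} with $j=1$ and $\eta$ small. Then for all $t\in[0,T]$ the curve $\gamma_t$ is an $\eta$-resonant line of $\om(t)$, with the same period and residue as $\gamma_0$, and $|\rho|\le C\eta$ on it. Let $P(t)$ be its monodromy matrix at $x(t)$, and write
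$$
\om:=\om(t,x(t))\,,\qquad U:=Dv(t,x(t))\,,\qquad N:=P(t)-I\,.
$$
Then
\begin{equation}\label{E:ode}
\dot\om=U\om\,,\qquad \dot N=UN-NU\,,\qquad \tr U=0\,,\qquad N\om=0\,,
\end{equation}
\begin{equation}\label{E:near}
\om=b(0)+o(1)\,,\quad U=a'(0)\otimes d\rho+o(1)\,,\quad N=\tau_0\,b'(0)\otimes d\rho+o(1)\,.
\end{equation}
\end{lemma}

\begin{proof}
By~\eqref{E:frozen}, $\Phi_t$ conjugates the flow of $\om(0)$ to that of $\om(t)$. Hence $\gamma_t$ is a closed vortex line with the same period $\tau$ and the same residue.

Suppose that $\gamma_{t'}\subset D$ for all $t'\le t$. Then $\gamma_t$ is homotopic to $\gamma_0$ in $D$. Since $|\om_\rho|\le\eta$, the coordinate $\rho$ oscillates by at most $\tau\eta$ on $\gamma_t$. Integrating the angular components of $\om(t)$ over one period, we find that
$$
(0,1)=\tau\, b(\rho)+O(\eta)
$$
at every point of $\gamma_t$. As $|\tau-\tau_0|<\eta$, this gives $b(\rho)=b(0)+O(\eta)$, and therefore $|\rho|\le C\eta$ by~\eqref{E:inj}. If $C\eta<h$, it follows that $\gamma_t$ never reaches $\p D$.

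The matrix $F=D\Phi_t(x(0))$ solves $\dot F=UF$. We have $\om(t,x(t))=F\om(0,x(0))$ and $P(t)=FP(0)F^{-1}$, which proves~\eqref{E:ode}. The first two relations in~\eqref{E:near} follow from~\eqref{E:close} and the bound on $\rho$. Likewise, $D\om(t)=b'(0)\otimes d\rho+o(1)$ along $\gamma_t$. Integrating the variational equation over the time $\tau=\tau_0+o(1)$, and using that $(b'(0)\otimes d\rho)^2=0$, we get the third relation.
\end{proof}

Note that $r=-\tr N=o(1)$. We shall always take $\eta$ so small that $|r|\le1$.

\section{Two Lyapunov functions on a closed vortex line}\label{S:lyap}

We now show that a solution with a nondegenerate resonant line can satisfy~\eqref{E:close} only for a limited time. The essential point is that the threshold $\eta$ does not depend on the residue, which may be arbitrarily small.

\subsection{A mismatch of first order}

\begin{proposition}\label{P:first}
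Assume that $a'(0)\wedge b'(0)\ne0$. There are $\eta,C>0$ with the following property. Let a solution satisfy~\eqref{E:close} with $j=1$, and let $\om(0)$ have an $\eta$-resonant line of residue $r$. Suppose either that $r>0$, or that $r\ne0$ and the torus is twisted. Then $T\le C/|r|$.
\end{proposition}

\begin{proof}
We use the notation of Lemma~\ref{L:transport}. The map induced by $N$ on $\R^3/\R\om$ has trace $-r$ and determinant $r$. By the Cayley--Hamilton theorem there is a covector $\zeta=\zeta(t)$ such that
\begin{equation}\label{E:CH}
N^2+rN+rI=\om\otimes\zeta\,.
\end{equation}
Applying this identity to $\om$, multiplying it by $N$, and differentiating it by means of~\eqref{E:ode}, we obtain respectively
\begin{equation}\label{E:zeta}
\zeta(\om)=r\,,\qquad \zeta N=0\,,\qquad \dot\zeta=-\zeta U\,.
\end{equation}
Moreover $\zeta=o(1)$, because $N^2=o(1)$ and $r=o(1)$. Define
$$
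z:=\zeta(n)\,,\qquad \Delta:=\det(n,Nn,\om)\,,\qquad y:=\frac{z}{|\Delta|^{1/2}}\,.
$$

We first claim that
\begin{equation}\label{E:bounds}
0<|\Delta|\le C\,,\qquad |y|\le C\qquad\text{on } [0,T]\,.
\end{equation}
By~\eqref{E:near}, $\Delta=\tau_0\,b'(0)\wedge b(0)+o(1)$. This gives the upper bound for $|\Delta|$, and it proves the whole claim if the torus is twisted. Suppose now that $r>0$. The basis $(n,e,\om)$ is close to the fixed basis $(n,e,b(0))$. Write
$$
Nn=p\,n+q\,e+\chi\,\om\,,\qquad Ne=\tilde p\,n+\tilde q\,e+\tilde\chi\,\om\,.
$$
All the coefficients are bounded, $\tilde p=o(1)$, and $\Delta=q\,\om_2$ with $\om_2=1/\tau_0+o(1)$. By~\eqref{E:CH} we have $z\om=(p+r)Nn+q\,Ne+rn$. The components of this identity along $n$ and $\om$ are
$$
p^2+pr+r=-q\tilde p\,,\qquad z=(p+r)\chi+q\tilde\chi\,.
$$
Since $0<r\le1$, we have $p^2+pr+r\ge\frac12(p^2+r)$. Hence $0<p^2+r\le|q|$ when $\eta$ is small. So $\Delta\ne0$ and $|z|\le C|q|^{1/2}$, which proves~\eqref{E:bounds}.

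Next we compute $\dot y$. Since $\Delta\neq0$, we can expand
$$
Un=c_1\,n+c_2\,Nn+c_3\,\om\,.
$$
By~\eqref{E:zeta},
$$
\dot z=-\zeta(Un)=-c_1z-c_3r\,.
$$
By~\eqref{E:CH}, $NUn=(c_1-c_2r)Nn-c_2r\,n+c_2z\,\om$. Using~\eqref{E:ode}, and in particular $\tr U=0$, we get
\begin{align*}
\dot\Delta&=\det(n,UNn-NUn,\om)+\det(n,Nn,U\om)\\
&=-\det(Un,Nn,\om)-\det(n,NUn,\om)=-(2c_1-c_2r)\Delta\,.
\end{align*}
The terms with $c_1$ cancel in $\dot y$, and we are left with $\dot y=-r|\Delta|^{-1/2}(c_3+\frac12c_2z)$. By Cramer's rule this is the exact identity
\begin{equation}\label{E:ydot}
\dot y=-\frac{r}{\Delta\,|\Delta|^{1/2}}\Big[\det(n,Nn,Un)+\frac z2\det(n,Un,\om)\Big]\,.
\end{equation}
In view of~\eqref{E:near} and $z=o(1)$, the bracket equals $\tau_0\,b'(0)\wedge a'(0)+o(1)$. It is therefore bounded away from zero for small $\eta$. By~\eqref{E:bounds}, the continuous function $\dot y$ satisfies $|\dot y|\ge c|r|$ on $[0,T]$, so it has a constant sign. Since $|y|\le C$, the proposition follows.
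\end{proof}

\subsection{A mismatch of second order}
When $a'$ and $b'$ are parallel, the bracket in~\eqref{E:ydot} has no definite sign, and we pass to the $2$-jet of the return map.

\begin{proposition}\label{P:second}
Assume that the torus is twisted, that $a'(\rho)=\lambda(\rho)b'(\rho)$ near $\rho=0$, and that $\lambda'(0)\ne0$. There are $\eta,C>0$ with the following property. If a solution satisfies~\eqref{E:close} with $j=2$, and $\om(0)$ has an $\eta$-resonant line of residue $r\ne0$, then $T\le C/r^2$.
\end{proposition}

\begin{proof}
\noindent{\it Step 1} (The moving section). Let $\Sigma_t$ be the section $\{\theta_2=x_2(t)\}$ through the particle $x(t)$. We use on it the coordinates $X=(\theta_1-x_1(t),\rho-x_\rho(t))$, and regard $e,n$ as the standard basis of the $X$-plane. Let $f_t$ be the germ at $X=0$ of the return map of $\om(t)$ to $\Sigma_t$.

Define a germ $\Psi_t:\Sigma_0\to\Sigma_t$ as follows: apply $\Phi_t$, and then slide for a short time $s$ along $\om(t)$ to reach $\Sigma_t$. Then $\Psi_t(0)=0$, $\Psi_0=\text{id}$, and by~\eqref{E:frozen}
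\begin{equation}\label{E:conj}
f_t\circ\Psi_t=\Psi_t\circ f_0\,.
\end{equation}
Let $g^s$ be the flow of $\om(0)$. Again by~\eqref{E:frozen}, the image of a point $Y\in\Sigma_0$ is $\Phi_t(g^{s(t)}Y)$, so it moves with velocity $v+\dot s\,\om$. As it stays on $\Sigma_t$, we have $\dot s=-(v_2-\dot x_2)/\om_2$. Thus $\p_t\Psi_t=V_t\circ\Psi_t$, where $V_t$ consists of the $\theta_1$- and $\rho$-components of
\begin{equation}\label{E:V}
v-\dot x-\frac{v_2-\dot x_2}{\om_2}\,\om\qquad\text{on }\Sigma_t\,,\qquad \dot x=v(t,x(t))\,.
\end{equation}
In particular $V_t(0)=0$. Put
$$
Q=Df_t(0)\,,\qquad J=D\Psi_t(0)\,,\qquad W=DV_t(0)\,,
$$
so that $\dot J=WJ$ and $Q=JQ_0J^{-1}$. Here and below the subscript $0$ refers to $t=0$. The flux of the vorticity defines the area form $\sigma_t(\xi,\xi')=\om_2(t,x(t))\,\xi\wedge\xi'$ on the tangent plane to $\Sigma_t$ at $x(t)$. It is preserved by $Q$, and $J$ carries $\sigma_0$ to $\sigma_t$.

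By~\eqref{E:close} and Lemma~\ref{L:transport}, the $2$-jets of $f_t$ and $V_t$ at the origin differ by $o(1)$ from those of the map $f_*$ in~\eqref{E:f*} and of the field $\nu(\rho)\,e$, respectively, where
\begin{equation}\label{E:nu}
\nu(\rho):=a_1(\rho)-a_1(0)-\big(a_2(\rho)-a_2(0)\big)\iota(\rho)\,.
\end{equation}
The eigenvalues $m^{\pm1}$ of $Q$ are close to $1$, so the principal logarithm $L:=\log Q$ is well defined. It is real and traceless, and
\begin{equation}\label{E:L}
L=JL_0J^{-1}\,,\qquad L=\iota'(0)\,e\otimes d\rho+o(1)\,.
\end{equation}

\noindent{\it Step 2} (A transported cubic form). Let $g$ be a germ fixing the origin whose derivative respects the area forms of its source and target. Denoting the latter form by $\sigma$, we associate with $g$ the cubic form
$$
\mathcal C[g](\xi):=\sigma\big(Dg\,\xi,\,D^2g(\xi,\xi)\big)\,,
$$
where the derivatives are taken at $0$. The chain rule gives $\mathcal C[g\circ\tilde g]=\mathcal C[g]\circ D\tilde g+\mathcal C[\tilde g]$. Put $G:=\mathcal C[f_t]$ and $H:=\mathcal C[\Psi_t]$. Then~\eqref{E:conj} yields
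\begin{equation}\label{E:GH}
G\circ J=G_0+H\circ Q_0-H\,.
\end{equation}

Consider the operator $\cT E:=E\circ Q-E$ on the four-dimensional space of cubic forms. Its eigenvalues are $m^{\pm1}-1$ and $m^{\pm3}-1$. Since $m+m^{-1}=2-r$, we find
$$
\det\cT=r^2(3-r)^2\ne0\,.
$$
Hence there is a unique cubic form $E=E_t$ with $\cT E=G$. As $\cT$ and $G$ are bounded,
\begin{equation}\label{E:Ebound}
|E|\le C/r^2\,.
\end{equation}
By~\eqref{E:GH} and $QJ=JQ_0$, the operator $\cT_0$ takes the same value on $E\circ J$ and on $E_0+H$. Therefore $E\circ J=E_0+H$.

Now $H(\xi)=\sigma_0\big(\xi,J^{-1}D^2\Psi_t(\xi,\xi)\big)$, and differentiating $\p_t\Psi_t=V_t\circ\Psi_t$ twice at the origin gives $\frac{d}{dt}\big(J^{-1}D^2\Psi_t(\xi,\xi)\big)=J^{-1}D^2V_t(J\xi,J\xi)$. So $\dot H=K\circ J$, where $K(\xi):=\sigma_t\big(\xi,D^2V_t(\xi,\xi)\big)$. We conclude that
\begin{equation}\label{E:Edot}
\dot E(\xi)+dE_\xi(W\xi)=K(\xi)\,.
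\end{equation}

\noindent{\it Step 3} (The Lyapunov function). Define
$$
\Delta:=\sigma_t(n,Ln)\,,\qquad y:=\frac{E(n)}{|\Delta|^{3/2}}\,.
$$
By~\eqref{E:L} and the twist condition, $c\le|\Delta|\le C$. Thus $|y|\le C/r^2$, and we can expand $Wn=c_1n+c_2Ln$. Since $\Delta=\sigma_0(J^{-1}n,L_0J^{-1}n)$ and $L^2$ is a multiple of the identity,
$$
\dot\Delta=-\sigma_t(Wn,Ln)-\sigma_t(n,LWn)=-2c_1\Delta\,.
$$
Introduce the operator $(\cL E)(\xi):=dE_\xi(L\xi)$. By~\eqref{E:Edot} and the homogeneity of $E$, we have $\dot E(n)=K(n)-3c_1E(n)-c_2(\cL E)(n)$. The terms with $c_1$ cancel once more:
\begin{equation}\label{E:ydot2}
\dot y=|\Delta|^{-3/2}\big[K(n)-c_2\,(\cL E)(n)\big]\,.
\end{equation}

Although $E$ may be large, $\cL E$ is not. Indeed, $\cT=\exp\cL-1=\psi(\cL)\cL$, where $\psi$ is the entire function $\psi(x)=(\exp x-1)/x$. The eigenvalues of $\cL$ are $o(1)$, so $\psi(\cL)$ is invertible and
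$$
\cL E=\psi(\cL)^{-1}G\,.
$$
The right-hand side is a continuous function of the $2$-jet of $f_t$ and of $\sigma_t$, also at the limit values corresponding to $\eta=0$. Let $\sigma_*:=\tau_0^{-1}\,n\wedge e\neq0$ be the limit of $\sigma_t(n,e)$. The limit of $G$ is $\sigma_*\iota''(0)\,\xi_\rho^3$. This form is annihilated by the limit of $\cL$, in view of~\eqref{E:L}, and $\psi(0)=1$. Hence
$$
(\cL E)(n)=\sigma_*\iota''(0)+o(1)\,.
$$
We also have $K(n)=\sigma_*\nu''(0)+o(1)$ and $c_2=\nu'(0)/\iota'(0)+o(1)$. So the bracket in~\eqref{E:ydot2} equals
$$
\sigma_*\Big(\nu''-\frac{\nu'\iota''}{\iota'}\Big)\Big|_{\rho=0}+o(1)\,.
$$
From~\eqref{E:nu}, $a'=\lambda b'$ and $b_1(0)=0$ we compute, at $\rho=0$,
$$
\iota'=\frac{b_1'}{b_2}\,,\quad \iota''=\frac{b_1''}{b_2}-\frac{2b_1'b_2'}{b_2^2}\,,\quad
\nu'=\lambda b_1'\,,\quad \nu''=\lambda'b_1'+\lambda b_1''-\frac{2\lambda b_1'b_2'}{b_2}\,.
$$
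Consequently $\nu''-\nu'\iota''/\iota'=\lambda'(0)\,b_1'(0)\ne0$. Thus for small $\eta$ the function $\dot y$ has a constant sign and $|\dot y|\ge c$. Together with $|y|\le C/r^2$ this proves the proposition.
\end{proof}

\section{Proof of Theorems~\ref{T:main} and~\ref{T:time}}\label{S:proof}

In the first step we create resonant lines with nonzero residue. This is the classical mechanism of Poincar\'e, Birkhoff and Melnikov, used for the same purpose in~\cite{KKP20}. We give direct proofs because we need it at low regularity and with an estimate of the residue. In the second step we apply the results of Section~\ref{S:lyap}.

We shall use the following perturbations. For a smooth function $\phi$ supported in the interior of $D$, take the vector field dual to the $1$-form $\phi\,d\theta_2$, and let $w_\phi\in\SVect(M)$ be its Leray projection. The two fields differ by a gradient, so
\begin{equation}\label{E:wphi}
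\rot w_\phi=-(\p_\rho\phi)\,\p_{\theta_1}+(\p_{\theta_1}\phi)\,\p_\rho\,.
\end{equation}

\medskip
\noindent{\bf Step 1:} We begin with generic initial conditions.

\begin{lemma}\label{L:generic}
Assume that the torus is twisted, and let $\eta>0$. If $\delta$ is small enough, then the set of $v\in B_\delta(u_0;1)$ whose vorticity has an $\eta$-resonant line with $r\ne0$ is open for the norm $\|\cdot\|_1$, and dense in this ball for the $C^\infty$ topology.
\end{lemma}

\begin{proof}
Openness follows from the implicit function theorem. To prove density, take $v\in B_\delta(u_0;1)$ and put $\om=\rot v$. Its return map $f=(f_1,f_2)$ to the section $\{\theta_2=0\}$ is defined for $|\rho|\le h/2$ and is $C^1$-close to $f_*$. We use the lift of $f$ that is close to~\eqref{E:f*}.

Since $\iota'\ne0$, the equation $f_1(\theta_1,\rho)=\theta_1$ defines a smooth closed curve $\Lambda=\{\rho=R(\theta_1)\}$ near $\{\rho=0\}$. Its image $f(\Lambda)$ is the graph of $\tilde R(\theta_1)=f_2(\theta_1,R(\theta_1))$. The vortex segments joining $\Lambda$ to $f(\Lambda)$ form a cylinder on which the form $dv^\flat=i_\om\mu$ vanishes. Hence $v$ has the same circulation along $\Lambda$ and $f(\Lambda)$. Applying the Stokes formula in the section, we get
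$$
\int_0^1\int_{R(\theta_1)}^{\tilde R(\theta_1)}\om_2(\theta_1,0,\rho)\,d\rho\,d\theta_1=0\,.
$$
As $\om_2>0$, the functions $R$ and $\tilde R$ agree at some point. This is a fixed point of $f$. For small $\delta$ the vortex line $\gamma$ through it is $\eta$-resonant.

Suppose that its residue vanishes. Parametrize $\gamma$ by $\theta_2$, so that $\theta_1=\vartheta(\theta_2)$ on it, and choose $\phi=\frac12(\theta_1-\vartheta(\theta_2))^2$ near $\gamma$. By~\eqref{E:wphi}, $\rot w_\phi=(\theta_1-\vartheta(\theta_2))\p_\rho$ near $\gamma$. So $\gamma$ is also a vortex line of $v+\eps w_\phi$, with the same period.

Take $\theta_2$ as time, and let $Y(s',s)$ be the propagator of the variational equation of $\om$ along $\gamma$ in the variables $(\theta_1,\rho)$. The perturbation adds $\eps/\om_2$ to the lower left entry of the matrix of this equation. By Duhamel's formula and periodicity,
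$$
\frac{dr}{d\eps}\Big|_{\eps=0}=-\int_0^1\frac{Y(s+1,s)_{12}}{\om_2(\gamma(s))}\,ds\,.
$$
As $\delta\to0$ the right-hand side tends to $-\tau_0\iota'(0)\ne0$, uniformly in $v$. Therefore $r\ne0$ for all small $\eps\ne0$.
\end{proof}

Next we estimate the residue along a ray of initial conditions. For $w\in\SVect(M)$, let $\Gamma(\theta_1)$ be the circulation of $w$ along the $\theta_2$-circle through $(\theta_1,0,0)$.

\begin{lemma}\label{L:ray}
Let $\eta>0$.
\begin{enumerate}
\item If the torus is twisted and $\theta_*$ is a nondegenerate critical point of $\Gamma$, then for small $\eps\neq0$ the field $\rot(u_0+\eps w)$ has an $\eta$-resonant line with
$$
r=-\eps\,\tau_0\,\iota'(0)\,\Gamma''(\theta_*)+O(\eps^2)\,.
$$
\item If the torus is not twisted, then there is $w$ such that $\rot(u_0+\eps w)$ has an $\eta$-resonant line with $r=2-2\cos(\eps\tau_0)$.
\end{enumerate}
\end{lemma}

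\begin{proof}
(1) The return map has the form $(\theta_1+\iota(\rho)+\eps g_1,\ \rho+\eps g_2)$, where $g_1$ and $g_2$ are smooth functions of $(\theta_1,\rho,\eps)$. Integrating along the unperturbed lines and using $i_{\rot w}\mu=dw^\flat$, we obtain
$$
g_2(\theta_1,0,0)=\tau_0\int_0^1(\rot w)_\rho(\theta_1,\theta_2,0)\,d\theta_2=\tau_0\,\Gamma'(\theta_1)\,.
$$
The system $\iota(\rho)+\eps g_1=g_2=0$ has the nondegenerate solution $(\theta_*,0)$ at $\eps=0$. It thus has a solution $(\theta_*,0)+O(\eps)$ for small $\eps$, which is a fixed point of the return map. At this point
$$
r=\det\begin{pmatrix}O(\eps)&\iota'(0)+O(\eps)\\ \eps\tau_0\Gamma''(\theta_*)+O(\eps^2)&O(\eps)\end{pmatrix},
$$
as claimed.

(2) Take $w=w_\phi$, where $\phi=\frac12(\theta_1^2+\rho^2)$ near the circle $\{\theta_1=\rho=0\}$. By~\eqref{E:wphi}, this circle remains a vortex line of period $\tau_0$. Since $b_1'(0)=0$, its transverse variational equation is $\dot\theta_1=-\eps\rho$, $\dot\rho=\eps\theta_1$. So $Q$ is the rotation through the angle $\eps\tau_0$.
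\end{proof}

\noindent{\bf Step 2:} To prove Theorem~\ref{T:main}, we first choose the torus. In a twisted shell $b'\ne0$, and the direction of $b$ is strictly monotone. Hence the tori with closed vortex lines are dense.

If $a'\wedge b'\not\equiv0$, we choose such a torus with $a'\wedge b'\ne0$, and Proposition~\ref{P:first} applies with $j=1$. Otherwise $a'=\lambda(\rho)b'$ for a smooth function $\lambda$. This function is not constant, since the shell is not affine. We then choose a torus with closed vortex lines and $\lambda'\ne0$, and Proposition~\ref{P:second} applies with $j=2$. Let $\eta$ and $C$ be given by the relevant proposition.

Take $\delta$ so small that Lemma~\ref{L:generic} holds, and that $\|v-u_0\|_j\le\delta$ implies the inequality in~\eqref{E:close}. Let $\cO$ be the set of $v_0\in B_\delta(u_0;j)$ whose vorticity has an $\eta$-resonant line with nonzero residue. It is open and dense by Lemma~\ref{L:generic}.

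Take $v_0\in\cO$, with residue $r$, and put $T:=2C|r|^{-j}$. Suppose that $\|\cS_t(v_0)-u_0\|_j\le\delta$ for all $t\le T$ at which the solution is defined. Then $t^*(v_0)>T$ by the continuation criterion, and~\eqref{E:close} holds on $[0,T]$. This contradicts the proposition. Therefore
\begin{equation}\label{E:escape}
\|\cS_t(v_0)-u_0\|_j>\delta\qquad\text{for some } 0<t\le2C|r|^{-j}\,,
\end{equation}
which proves Theorem~\ref{T:main}.

Under the hypotheses of Theorem~\ref{T:time}, Proposition~\ref{P:first} applies to the given torus, and we choose $\delta$ so that $\|v-u_0\|_1\le\delta$ implies the inequality in~\eqref{E:close}. For $v_0=u_0+\eps w$, Lemma~\ref{L:ray} provides an $\eta$-resonant line with $|r|\ge c(w)|\eps|$ in case (1), and with $r\ge c\,\eps^2>0$ in case (2). The same argument then gives~\eqref{E:escape} with $j=1$, and this completes the proof. \qed

\begin{remark}\label{R:directions}
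The directions $w$ admitted in Theorem~\ref{T:time}(1) form an open and dense subset of $\SVect(M)$. Indeed, adding a field $w_\phi$ changes $\Gamma$ by an arbitrary smooth function, and Morse functions are dense on the circle. In the case $j=2$ of Theorem~\ref{T:main}, Lemma~\ref{L:ray}(1) and~\eqref{E:escape} bound the escape time in these directions by $C(w)/\eps^2$.
\end{remark}

\begin{remark}\label{R:interp}
Fix $k>j+1$ and $A>0$. Interpolating $\|\cdot\|_j$ between $L^2$ and $C^k$, we find $\delta'>0$ such that every solution starting in $\cO$ reaches either a distance $A$ from $u_0$ in $C^k$, or a distance $\delta'$ from $u_0$ in $L^2$. So if $u_0$ happens to be stable in the energy norm, then the $C^k$ norm of generic nearby solutions attains values that tend to infinity as the perturbation tends to zero.
\end{remark}

\begin{remark}\label{R:sharp}
Sections~\ref{S:lines} and~\ref{S:lyap} use only~\eqref{E:frozen}, incompressibility and the closeness~\eqref{E:close} on $D$. For an argument of this kind the exclusion of affine shells is necessary. Indeed, let $a=\lambda b+c$, and let $\om(0)$ be any divergence-free field close to $\om_0$ in the shell. Put
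$$
\om(t,\theta,\rho):=\om(0,\theta-tc,\rho)\,,\qquad v:=\lambda\om+c\,.
$$
Then $\p_t\om+[v,\om]=0$, and the pair $(v,\om)$ stays close to $(u_0,\om_0)$ for all time. Of course, in general it violates the relation $\om=\rot v$, and a proof of instability for affine shells would have to use this relation.
\end{remark}

\appendix

\section{Some examples}\label{App}

The hypotheses of the theorems are unaffected by a reparametrization of $\rho$ or by a rescaling of the angles, so they can be checked in any convenient coordinates.

\subsection*{Shear flows on $\T^3$}
For $u_0=a_1(\rho)\p_{\theta_1}+a_2(\rho)\p_{\theta_2}$ on the flat torus we have $b=(-a_2',a_1')$. Hence
$$
b\wedge b'=a'\wedge a''\,,\qquad a'\wedge b'=\tfrac12\big(|a'|^2\big)'\,.
$$
A shell is twisted when the curve $a$ is regular and has nonzero curvature. It is then affine exactly when $a$ runs along a circle with constant speed, that is, when $u_0$ is a Beltrami shear flow plus a constant field. On a twisted shell, Theorem~\ref{T:main} applies with $j=1$ if the speed $|a'|$ is not constant. It applies with $j=2$ if the speed is constant but the curvature is not.

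\subsection*{Shear flows on $\mathbb S^3$}
Write the points of the round sphere as $(\sqrt\rho\,e^{i\theta_1},\sqrt{1-\rho}\,e^{i\theta_2})$, with angles of period $2\pi$ and $\mu=\frac12d\theta_1\wedge d\theta_2\wedge d\rho$. Every field $u_0=a_1(\rho)\p_{\theta_1}+a_2(\rho)\p_{\theta_2}$ is steady~\cite{KKP14}. Its dual $1$-form is $\rho a_1\,d\theta_1+(1-\rho)a_2\,d\theta_2$, and so
$$
b=\big(-2((1-\rho)a_2)',\ 2(\rho a_1)'\big)\,.
$$
A shell is affine when $u_0-\lambda\om_0$ is a Killing field on it for some constant $\lambda$. For instance, $a=(\rho,1)$ gives $b=(2,4\rho)$, $b\wedge b'=8$ and $a'\wedge b'=4$, so that Theorems~\ref{T:main} and~\ref{T:time}(1) apply. On the other hand, the explicit example $a=(1+\rho)(1,-1)$ of~\cite{KKP20} satisfies $a=-\frac14b+(1,-\frac12)$, and belongs to the exceptional class.

\subsection*{Vortex rings}
Consider a smooth axisymmetric steady flow without swirl in a domain of revolution, and a family of closed meridional streamlines on which the vorticity does not vanish. Take for $\theta_1$ the normalized time along these streamlines, and for $\theta_2$ the azimuth. Then $a=(\Omega(\rho),0)$ and $b=(0,F(\rho))$. Here $\Omega$ is the frequency of the meridional motion, and $F$ is the azimuthal vorticity divided by the distance to the axis. All the vortex lines are closed and $a'\wedge b'=\Omega'F'$. By Theorem~\ref{T:time}(2), the flow is unstable as soon as $\Omega'F'\ne0$ on one streamline.

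\end{document}
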